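\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Sp{\mathbb{S}}
\def\Hy{\mathbb{H}}
\def\B{\mathbb{B}}
\def\Xb{\overline{X}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{The quasiconformal Riemann mapping problem and chord-arc domains in space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\begin{minipage}{120mm}
{\small{\bf Abstract}.
We prove that a domain in $\R^3$ with Ahlfors-regular boundary is a quasiconformal image of the unit ball if and only if it is uniformly simply connected and its complement is linearly locally connected. For an arbitrary domain in $\R^3$, these two conditions and a bound on discrete moduli are necessary and sufficient. As applications, we determine for $n\neq4$ which quasisymmetric or bi-Lipschitz embeddings of a hyperplane extend to $\R^n$, and we obtain the invariance of Carleson measures under pull-back and push-forward for chord-arc domains in space that satisfy the two conditions.}
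\end{minipage}
\end{center}

\vskip1cm

\section{Introduction}

A closed set $\Sigma\subset\R^n$ is called Ahlfors-regular if the $(n-1)$-dimensional Hausdorff measure of $\Sigma\cap B(x,r)$ is comparable to $r^{n-1}$ for $x\in\Sigma$ and $0<r<\diam\Sigma$. By a chord-arc domain we mean a bounded uniform domain $\Omega$ with Ahlfors-regular boundary. A positive measure $\mu$ on $\Omega$ is a Carleson measure if the ratios
$$r^{1-n}\mu(\Omega\cap B(x,r)),\qquad x\in\partial\Omega,\ r>0,$$
are bounded, and a vanishing one if moreover they tend to $0$ with $r$, uniformly in $x$. We write $CM(\Omega)$ and $CM_0(\Omega)$ for the two classes.

In the plane these objects are studied by transporting them to the disk. Building on Semmes \cite{Se} and Zinsmeister \cite{Zi}, Wei and Zinsmeister \cite{WZ} showed that both classes are preserved by suitable quasiconformal maps of the disk onto the interior of a chord-arc curve. They applied this to the Teichm\"uller theory of such curves. Their work, like its later developments \cite{Ma,Li}, starts from the Riemann mapping theorem.

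In space all conformal maps are M\"obius, and it is a long-standing problem to decide which domains of $\R^3$ are quasiconformally equivalent to the unit ball $\B^3$ (see \cite{GV,G3}). In 1965, Gehring and V\"ais\"al\"a \cite{GV,G1} found a necessary condition. Put $\Sp^3=\R^3\cup\{\infty\}$.

\begin{theorem}\label{GV}
If $\Omega\subset\R^3$ is quasiconformally equivalent to $\B^3$, then $K=\Sp^3\setminus\Omega$ is linearly locally connected:
\begin{description}
\item[(G1)] there is $c\geqslant1$ such that, for all $x\in\R^3$ and $r>0$, any two points of $K\cap\overline B(x,r)$ lie in a continuum in $K\cap\overline B(x,cr)$, and any two points of $K\setminus B(x,r)$ lie in a continuum in $K\setminus B(x,r/c)$.
\end{description}
\end{theorem}

The problem has been solved for domains of special shapes. Gehring \cite{G1} treated complements of closed planar Jordan regions. In 1989, V\"ais\"al\"a \cite{V3} proved that a cylinder $G\times\R$ over a simply connected domain $G$ is equivalent to $\B^3$ exactly when $G$ is internally chord-arc. Meyer \cite{Me} constructed the maps for a class of fractal domains, the snowballs. The theorem of Bonk and Kleiner \cite{BK} parametrizes surfaces, but it does not parametrize the regions they bound: even a bi-Lipschitz sphere can be wildly embedded \cite{G2}.

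We add to (G1) a scale invariant form of simple connectivity.

\begin{definition}
A domain $\Omega\subsetneq\R^n$ is uniformly simply connected if
\begin{description}
\item[(G2)] for every $M$ there is $M'$ such that each closed curve $\gamma\subset\Omega$ with $\diam\gamma\leqslant M\dist(\gamma,\partial\Omega)$ bounds a singular disk $\Delta\subset\Omega$ with $\diam\Delta\leqslant M'\dist(\Delta,\partial\Omega)$.
\end{description}
\end{definition}

Our main result is that \emph{a domain in $\R^3$ with Ahlfors-regular boundary is quasiconformally equivalent to $\B^3$ if and only if it satisfies} (G1) \emph{and} (G2). The domain need not be bounded or uniform, and its boundary need not be a surface. For arbitrary boundaries we obtain a characterization with one more condition, which is a modulus estimate.

In Section 2 we recall what we need about the quasihyperbolic metric and state the results. In Section 3 we show how to replace a quasi-isometry by a quasiconformal map. In Section 4 we prove that (G1) and (G2) make the domain Gromov hyperbolic, with a $2$-sphere at infinity. In Section 5 we uniformize this sphere and finish the proof. Section 6 contains the applications.

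\section{Quasihyperbolic geometry}

Let $\Omega\subsetneq\R^n$ be a domain and $d(z)=\dist(z,\partial\Omega)$. The quasihyperbolic metric $k$ has length element $|dz|/d(z)$. The space $X=(\Omega,k)$ is proper and geodesic. We denote its balls by $B_k(x,r)$ and its geodesics by $[x,y]$. For a half-space, $X$ is the hyperbolic space $\Hy^n$. We use freely the estimates
$$|x-y|\leqslant(e^{k(x,y)}-1)\,d(x),\qquad d(y)\leqslant e^{k(x,y)}d(x).$$
For a connected set $E\subset\Omega$, a bound on the $k$-diameter is equivalent to a bound on $\diam E/\dist(E,\partial\Omega)$. So (G2) says that, for some function $\varrho$, every loop in a ball $B_k(x,r)$ is null-homotopic in $B_k(x,\varrho(r))$. We call $\Omega$ \emph{uniformly contractible} if $B_k(x,r)$ itself is always contractible in $B_k(x,\varrho(r))$. Quasiconformal homeomorphisms are quasi-isometries for $k$ \cite{GO}. Hence a quasiconformal image of the ball is uniformly contractible and quasi-isometric to $\Hy^n$.

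Suppose that $X$ is Gromov hyperbolic. Fix $o\in X$, let $(x|y)$ be the Gromov product at $o$, and let $\Xb=X\cup Z$ be the Gromov compactification. By \cite[Chapter 4]{BHK} there are $\epsilon>0$ and a metric $\sigma\leqslant1$ on $\Xb$, inducing its topology, such that
\begin{equation}\label{sigma}
\sigma(x,y)\asymp e^{-\epsilon(x|y)}\min\{1,k(x,y)\},\qquad x\neq y.
\end{equation}
Here $k(x,y)=\infty$ if $x$ or $y$ is in $Z$. We denote open and closed $\sigma$-balls in $\Xb$ by $D(\xi,r)$ and $\overline D(\xi,r)$. Each ball $B_k(x,r)$ is covered by $N(r)$ balls of radius $1$, so $Z$ is doubling \cite[Section 9]{BS}. In particular $\Xb$ has finite topological dimension.

The next lemma gives the Gehring--Hayman and separation properties. It is due to Bonk, Heinonen and Koskela \cite[Chapter 7]{BHK}; see also \cite{BB}.

\begin{lemma}\label{GH}
If $X$ is Gromov hyperbolic, there is $C_0$ such that every curve $\alpha\subset\Omega$ from $x$ to $y$ satisfies $\length[x,y]\leqslant C_0\length\alpha$ and meets $B(p,C_0d(p))$ for each $p\in[x,y]$. Lengths and balls are Euclidean.
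\end{lemma}

A metric space is $\lambda$-LLC if any two points of a ball of radius $r$ are joined by a path in the concentric ball of radius $\lambda r$, and any two points outside it are joined by a path outside the concentric ball of radius $r/\lambda$. Let $V$ be a maximal $s$-separated subset of a compact metric space. A \emph{chain} is a sequence of distinct points of $V$ with consecutive distances less than $2s$. The \emph{modulus} of a family of chains is the minimum of $\sum_V\omega(v)^2$ over all $\omega:V\to[0,\infty)$ whose sum along each chain of the family is at least $1$. We use the theorem of Bonk and Kleiner \cite[Theorem 11.1]{BK} for the approximations given by such nets.

\begin{lemma}\label{BK}
Let $Z$ be a doubling LLC metric space homeomorphic to $\Sp^2$, and let $\Psi:(0,\infty)\to(0,\infty]$ tend to $0$ at infinity. Suppose that for all $s$, $V$ and all disjoint continua $E,F$ with $s\leqslant\diam E\leqslant\diam F$, the chains joining the $s$-neighborhoods of $E$ and $F$ have modulus at most $\Psi(\dist(E,F)/\diam E)$. Then $Z$ is quasisymmetrically equivalent to $\Sp^2$.
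\end{lemma}

We can now state the results. From Ahlfors regularity of $\partial\Omega$ we need only its consequence
\begin{equation}\label{reg}
\vol\{z\in\Omega\cap B(x,r):\ d(z)<\delta\}\leqslant C\delta r^2,\qquad x\in\R^3,\ 0<\delta<r.
\end{equation}

\begin{theorem}\label{main}
Let $\Omega\subsetneq\R^3$ be a domain with Ahlfors-regular boundary, or more generally one satisfying \eqref{reg}. Then $\Omega$ is quasiconformally equivalent to $\B^3$ if and only if it satisfies {\rm(G1)} and {\rm(G2)}.
\end{theorem}

\begin{theorem}\label{general}
Let $\Omega\subsetneq\R^3$ be any domain. If it satisfies {\rm(G1)} and {\rm(G2)}, then $X$ is Gromov hyperbolic and $Z$ is an LLC $2$-sphere. The domain is quasiconformally equivalent to $\B^3$ if and only if it satisfies {\rm(G1)}, {\rm(G2)} and
\begin{description}
\item[(G3)] there is $C_*\geqslant10$ such that, whenever $\xi\in Z$, $C_*s\leqslant r\leqslant1$ and $V\subset Z$ is a maximal $s$-separated set, the chains from $D(\xi,r)$ to $Z\setminus D(\xi,2r)$ have modulus at most $C_*$.
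\end{description}
\end{theorem}

\begin{theorem}\label{rigid}
Let $n\geqslant3$, $n\neq4$, and let $\Omega\subsetneq\R^n$ be uniformly contractible. Then every quasi-isometry $\Hy^n\to X$ is at bounded distance from a bi-Lipschitz homeomorphism $\Hy^n\to X$. Consequently, a proper subdomain of $\R^n$ is quasiconformally equivalent to the ball if and only if it is uniformly contractible and quasi-isometric to $\Hy^n$.
\end{theorem}

All constants below depend only on the constants and functions in the hypotheses, unless we say otherwise. In particular this is true of the dilatation of the maps obtained.

\begin{remark}
Condition \eqref{reg} cannot be omitted from Theorem \ref{main}. The cylinder over a snowflake domain satisfies {\rm(G1)} and {\rm(G2)}, and by \cite{V3} it is not equivalent to $\B^3$.
\end{remark}

\section{On quasi-isometries}

We begin with a standard consequence of uniform contractibility.

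\begin{lemma}\label{approx}
Let $\Omega$ be uniformly contractible and $P$ a separable metric space of dimension at most $N$. Let $\phi:P\to X$ be a map such that each point has a neighborhood whose image has diameter at most $L$. Suppose that $\phi$ is continuous on a neighborhood of a closed, possibly empty, set $A$. Then there is a continuous map $P\to X$ which agrees with $\phi$ on $A$ and is within $R(L,N,\varrho)$ of $\phi$.
\end{lemma}

\begin{proof}
Let $A'$ be a closed neighborhood of $A$ near which $\phi$ is continuous. Take a locally finite open cover $\{W_i\}$ of multiplicity at most $N+1$, such that $\phi(W_i)$ has diameter at most $L$, and at most $1/100$ if $W_i$ meets $A'$. Send the $i$-th vertex of its nerve to a point of $\phi(W_i)$. Extend affinely to the simplices whose vertices have mutual $k$-distances at most $1/50$. Extend to the other simplices by uniform contractibility, one skeleton at a time. Composing with a partition of unity, we get a continuous map $\phi'$ at bounded distance from $\phi$. For $p\in A'$ we have $|\phi'(p)-\phi(p)|<d(\phi(p))/10$. So we may interpolate linearly between $\phi$ on $A$ and $\phi'$ outside $A'$.
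\end{proof}

For the rest of this section $n\geqslant3$ and $n\neq4$. We use four results of geometric topology.

\begin{description}
\item[(T1)] (Edwards \cite{Ed} for $n=3$, Stallings \cite{St} for $n\geqslant5$.) An open subset of $\R^n$ which is contractible and simply connected at infinity is homeomorphic to $\R^n$.

\item[(T2)] (Jakobsche \cite{Ja} for $n=3$, Chapman and Ferry \cite{CF} for $n\geqslant5$.) For every $\eta>0$ there is $\eta'>0$ with the following property. Let $Y$ be homeomorphic to $\Sp^n$, and let $G:Y\to\Sp^n$ and $G':\Sp^n\to Y$ be continuous. Suppose that $GG'\simeq\id$ by a homotopy whose tracks have diameter less than $\eta'$, and $G'G\simeq\id$ by a homotopy whose tracks have $G$-images of diameter less than $\eta'$. Then $G$ is within $\eta$ of a homeomorphism.

\item[(T3)] (Edwards and Kirby \cite[Theorem 5.1]{EK}.) Let $E$ be a compact subset of an open set $U\subset\R^n$, and $\eta>0$. Every embedding $U\to\R^n$ sufficiently close to the inclusion agrees on $E$ with a homeomorphism of $\R^n$ that is within $\eta$ of the identity.

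\item[(T4)] (Tukia and V\"ais\"al\"a \cite[Section 7]{TV}, after Sullivan.) Let $F$ be a homeomorphism between proper subdomains of $\R^n$ such that $F$ and $F^{-1}$ are uniformly continuous for the quasihyperbolic metrics. Then $F$ is within quasihyperbolic distance $1$ of a homeomorphism which is bi-Lipschitz for these metrics. The constant depends only on $n$ and the moduli of continuity.
\end{description}

Two ideas in the next proof are borrowed. Shrinking a negatively curved space to turn bounded control into small control is familiar in controlled topology (see \cite{FW}). Obtaining uniform estimates from finitely many local models is the device of \cite{Ca,TV}. For related results on manifolds of bounded geometry in high dimensions, see \cite{At}.

\begin{proof}[Proof of Theorem \ref{rigid}]
A bi-Lipschitz map between conformal metrics is quasiconformal, so the second assertion follows from the first and Section 2.

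By Lemma \ref{approx} we may assume that the quasi-isometry $f:\Hy^n\to X$ is continuous. Averaging a quasi-inverse with a Whitney partition of unity, in half-space coordinates, gives a Lipschitz quasi-inverse $g:X\to\Hy^n$. Then $gf\simeq\id$ along geodesics, and $fg\simeq\id$ by Lemma \ref{approx} applied to $\Omega\times[0,1]$. Both homotopies have bounded tracks. Let $L$ bound the diameters of the tracks of the first and of the $g$-images of the tracks of the second. All these maps and homotopies are proper. By (T1), the one-point compactification $Y$ of $\Omega$ is a sphere.

\medskip
\emph{In the first step, we construct local charts.} Let $\delta_0\in(0,1)$ be a small number, depending only on $n$, which is fixed in the third step. Write $\Hy^n=\R^{n-1}\times\R$, with metric $e^{-2s}|dx|^2+ds^2$, and put
$$\Lambda(x,s)=(x/A_0,\ s/R_0)\in\R^n\subset\Sp^n.$$
Given $\eta'>0$, we can choose $R_0$ and $A_0$ so that $e^{2R_0}$ is an integer and $\Lambda$ sends every set $E$ of hyperbolic diameter at most $L$ to a set of spherical diameter less than $\eta'$. Indeed, take $m$ and $R_0/L$ large. If $s\geqslant mR_0$ throughout $E$, then $\Lambda E$ is close to $\infty$. Otherwise $s$ varies on $E$ by at most $L$ and $x$ by at most $C(L)e^{mR_0}$, so it suffices to take $A_0$ large.

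Consider the isometries
$$T=T_{j,a}:\ (x,s)\mapsto\big(e^{2jR_0}(x+A_0a),\ s+2jR_0\big),\qquad j\in\Z,\ a\in\Z^{n-1},$$
and put $G_T=\Lambda T^{-1}g$. The maps $G_T$ and $fT\Lambda^{-1}$, extended to the compactifications, satisfy the hypotheses of (T2). Hence $G_T$ is within $\eta$ of a homeomorphism $Y\to\Sp^n$. If $\eta$ is small in terms of $\delta_0$, its inverse restricts to an embedding $\psi_T:[-4,4]^n\to\Omega$ such that
\begin{equation}\label{chart}
|G_T\psi_T-\id|<\delta_0,\qquad \psi_T([-4,4]^n)\supset G_T^{-1}([-3,3]^n).
\end{equation}
We arrange this at first with $\delta_0/2$ and $7/2$ in place of $\delta_0$ and $3$.

\medskip
\emph{In the second step, we reduce the charts to finitely many models.} Put $z_T=f(T(0,0))$. Let $S_T(z)=2^{-m}z-v$, where $m\in\Z$ is defined by $2^m\leqslant d(z_T)<2^{m+1}$ and $v\in\Z^n$ is a lattice point nearest to $2^{-m}z_T$. Since $e^{2R_0}$ is an integer, we have:
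\begin{description}
\item[(F)] over all pairs $T,T'$ with $T(0,0)$ and $T'(0,0)$ within a given distance, the maps $T^{-1}T'$ and $S_TS_{T'}^{-1}$ take only finitely many values.
\end{description}
There is $r_0$ such that $G_T^{-1}([-5,5]^n)\subset B_k(z_T,r_0)$ for all $T$. The sets $E_T=S_T(B_k(z_T,r_0))$ are uniformly bounded. The maps $G_TS_T^{-1}$ are defined, uniformly bounded and uniformly Lipschitz on the Euclidean balls of a fixed radius centered in $E_T$. Their graphs over $E_T$ therefore form a totally bounded family in the Hausdorff metric.

So there is a finite list of indices such that, for each $T$ and some $T'$ in the list, $G_TS_T^{-1}$ and $G_{T'}S_{T'}^{-1}$ are both defined on $E_T\cup E_{T'}$ and differ there by less than $\delta_0/2$. Replace $\psi_T$ by $S_T^{-1}S_{T'}\psi_{T'}$. Then \eqref{chart} holds, and \emph{the maps $S_T\psi_T$ form a finite set}.

\medskip
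\emph{In the third step, we glue the charts.} Let $N_r$ denote open $r$-neighborhoods in the maximum norm, with $r\leqslant1/4$. If $A,A'$ are unions of closed unit lattice cubes, then $N_r(A)\cap N_r(A')=N_r(A\cap A')$. We call $\Lambda T_{j,0}^{-1}$ the coordinates of level $j$. The coordinates $\Lambda T_{j,a}^{-1}$ differ from them by the translation $(a,0)$. An \emph{$(r,\delta)$-section of level $j$ over $A$} is an embedding $\Theta:N_r(A)\to\Omega$ with $|G_{T_{j,0}}\Theta-\id|<\delta$.

Suppose that we are given such a section, with $\delta_0\leqslant\delta<1$, and a family of pairwise disjoint closed lattice cubes in $\R^{n-1}\times[-1,1]$. Let $Q$ be one of them. Pass to the coordinates of that $T=T_{j,a}$ for which $Q\subset[0,1]^{n-1}\times[-1,1]$. By \eqref{chart},
$$\tau=\psi_T^{-1}\Theta:\ N_r(A\cap Q)\to\R^n$$
is a well-defined embedding within $2\delta$ of the inclusion. There are finitely many possible sets $A\cap Q$. So if $\delta$ is small, (T3) gives a homeomorphism $\hat\tau$ of $\R^n$, close to the identity, which equals $\tau$ on $N_{r/2}(A\cap Q)$. If $A\cap Q$ is empty we take $\hat\tau=\id$.

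The map $\Theta$ on $N_{r/2}(A)$ and the maps $\psi_T\hat\tau$ on the disjoint sets $N_{r/2}(Q)$ agree on overlaps. Their union $\Theta'$ satisfies $|G_{T_{j,0}}\Theta'-\id|<\delta'$, where $\delta'\to0$ as $\delta\to0$ for fixed $r$. If $\Theta'(y)=\Theta'(y')$ then $|y-y'|<2\delta'$. When $2\delta'<r/4$ and $y\in N_{r/4}(A\cup\bigcup Q)$, both points then lie in one piece, so $y=y'$. Thus we have an $(r/4,\delta')$-section over $A\cup\bigcup Q$ which equals $\Theta$ near $A$.

A horizontal layer of cubes splits, by parity, into $2^{n-1}$ families of disjoint cubes. Starting with $A=\emptyset$, we obtain in $2^{n-1}$ operations a section $\Theta_j$ of level $j$ over $\R^{n-1}\times[0,1]$, for every $j$. The change from level $j-1$ to level $j$ is
$$(u,t)\mapsto(e^{-2R_0}u,\ t-2),$$
which does not increase distances. So $\Theta_{j-1}$ becomes a section of level $j$ over $\R^{n-1}\times[-2,-1]$, with the same $r$ and $\delta$. Together with $\Theta_j$ it forms a section over the two layers. In $2^{n-1}$ further operations we extend it across $\R^{n-1}\times[-1,0]$, without changing it near those layers. There are $2^n$ operations in all, so a small $\delta_0$ depending on $n$ allows all of them.

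The sections now fit together to a local homeomorphism $F:\Hy^n\to\Omega$, and $gF$ is at bounded distance from the identity. Thus $F$ is at bounded distance from $f$. In particular it is proper, hence a covering. Since $\Omega$ is simply connected, $F$ is a homeomorphism.

\medskip
\emph{Finally, we check uniform continuity.} Say that sections $\Theta_j$, $j\in\Z$, have finite type if for each bounded $E\subset\R^n$ the partially defined maps
$$y\mapsto S_{T_{j,a}}\Theta_j(y+(a,0)),\qquad y\in E,$$
form a finite set as $j$ and $a$ vary. If this holds before an operation, then $\tau=(S_T\psi_T)^{-1}S_T\Theta$ takes finitely many values. We choose one $\hat\tau$ for each value, and use it at all places and levels. By (F), finite type is then preserved by each operation and by the change of level.

It follows that the restrictions of the maps $S_TFT$ to any fixed closed hyperbolic ball form a finite set of embeddings. The points $T(0,0)$ are coarsely dense and $F$ is a quasi-isometry. Hence $F$ and $F^{-1}$ are uniformly continuous, and (T4) completes the proof. The finite lists can be chosen at once for all pairs $(\Omega,f)$ with the given constants, so the result is quantitative.
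\end{proof}

\section{The sphere at infinity}

In this section $\Omega\subsetneq\R^3$ satisfies (G1) and (G2). Note that $K=\Sp^3\setminus\Omega$ is connected, by (G1). Homology, \v Cech cohomology and linking numbers have coefficients in $\Z/2$.

\begin{lemma}\label{UC}
The domain $\Omega$ is uniformly contractible.
\end{lemma}

\begin{proof}
Let $U=B_k(x,t)$, where $t=\varrho(r)\geqslant r$, and normalize $d(x)=1$. Let $K'$ be the component of $\Sp^3\setminus U$ that contains $K$, and put $U'=\Sp^3\setminus K'$. This is a connected open set with connected complement. It is therefore aspherical, by the sphere theorem \cite[Section 26]{Pa}. The inclusion $B_k(x,r)\to U'$ is trivial on $\pi_1$, so it is null-homotopic.

The set $K'$ contains the exterior of $B(x,e^t)$ and the open $e^{-t}$-neighborhood of $K$. Hence $U'\subset B(x,e^t)$ and $d\geqslant e^{-t}$ on $U'$. So the $k$-diameter of $U'$ is bounded in terms of $r$.
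\end{proof}

The first half of the next proof is a form of the lens condition of Alestalo and V\"ais\"al\"a \cite{AV}.

\begin{lemma}\label{hyp}
The space $X$ is Gromov hyperbolic.
\end{lemma}

\begin{proof}
Fix a Whitney decomposition of $\Omega$ into closed dyadic cubes of $k$-diameter at most $1$. We first show that a closed curve $\gamma$ of $k$-length $\ell$ is null-homologous in a union of at most $C(1+\ell)$ cubes. Let $x_0\in\gamma$, $b=\diam\gamma$, $u(x)=\dist(x,\gamma)$ and $\eta=1/(6c)$. Put
$$B=\overline B(x_0,3cb),\qquad W=\{x\in B:\ \dist(x,K)\geqslant\eta u(x)\}.$$
Then $W$ is compact and $\gamma\subset W\subset\Omega$.

We claim that no closed polygon $\beta\subset\R^3\setminus W$ links $\gamma$. This is clear if $\beta$ misses $B$. Otherwise subdivide $\beta$ by points $x_i\in B$, so that the arc from $x_i$ to $x_{i+1}$ either has diameter at most $\eta u(x_i)$ or misses the interior of $B$. Choose $y_i\in K$ with $|x_i-y_i|<\eta u(x_i)$.

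For an arc of the first kind, $y_i$ and $y_{i+1}$ are within $3\eta u(x_i)$ of $x_i$. By (G1) they are joined by a continuum in $K\cap\overline B(x_i,u(x_i)/2)$. For an arc of the second kind, they lie outside $B(x_0,2cb)$, and they are joined by a continuum in $K\setminus B(x_0,2b)$. Replace these continua by paths so close to them that they miss a fixed singular disk in $\Omega$ bounded by $\gamma$. The paths form a closed curve $\beta'$ that does not link $\gamma$. Using the segments from $x_i$ to $y_i$, write $\beta-\beta'$ as a sum of loops. Each lies in some $B(x_i,u(x_i))$ or in $\Sp^3\setminus\overline B(x_0,b)$. These sets are simply connected and miss $\gamma$, which proves the claim.

By Alexander duality, $\gamma$ is null-homologous in the union of the Whitney cubes that meet $W$. Boundedly many of them have side at least $b$. If such a cube $Q$ has side $l_Q<b$, then $\gamma$ comes within $Cl_Q$ of $Q$, and so it has length at least $l_Q/2$ within $C'l_Q$ of $Q$. The number of these cubes is therefore at most
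$$\int_\gamma\ \sum_{Q:\ \dist(z,Q)\leqslant C'l_Q}\frac{2}{l_Q}\ |dz|\ \lesssim\int_\gamma\frac{|dz|}{d(z)}=\ell,$$
because the cubes in the sum have $l_Q\gtrsim d(z)$ and there are boundedly many of each size.

Now let $\alpha$ be a $t$-detour, that is, a curve from $x$ to $y$ that avoids $B_k(p,t)$ for some point $p$ of a geodesic $[x,y]$. Let $\ell$ be its $k$-length, and let $\gamma=\alpha\cup[x,y]$. Consider the map
$$\Phi(q)=\big(k(x,q)-k(x,p),\ k(q,[x,y])\big),$$
whose coordinates are $1$-Lipschitz. It sends $[x,y]$ isometrically onto a segment of the horizontal axis containing $[-t,t]$. Since $k(p,q)\leqslant|\Phi_1(q)|+2\Phi_2(q)$, it sends $\alpha$ into $\{(a_1,a_2):a_2\geqslant0,\ |a_1|+2a_2\geqslant t\}$. So $\Phi(\gamma)$ winds once around each point of a triangle of area $t^2/2$. The image of any set in which $\gamma$ bounds must cover this triangle. Each Whitney cube has image of area at most $1$, so $t^2\lesssim1+\ell$.

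By a theorem of Bonk \cite{Bo}, a geodesic space is Gromov hyperbolic if the infimal length of a $t$-detour, divided by $t$, tends to infinity with $t$. The lemma follows.
\end{proof}

\begin{lemma}\label{cone}
There is $R$ with the following property. For every $w\in X$ there is a continuous map $h_w:\Xb\times[-1,\infty]\to\Xb$ with $h_w(x,-1)=w$ and $h_w(x,\infty)=x$, such that for $t<\infty$ the point $h_w(x,t)$ is in $X$ and within $k$-distance $R$ of $\gamma_x(t)$. Here $\gamma_x$ is a unit speed geodesic from $w$ to $x$, continued as a constant beyond its endpoints in $X$.
\end{lemma}

\begin{proof}
By hyperbolicity, $\phi(x,t)=\gamma_x(t)$ has bounded local oscillation on $\Xb\times[-1,\infty)$. It is continuous near the closed set
$$\{t=-1\}\cup\{x\in X,\ t\geqslant k(w,x)+1\}.$$
Apply Lemma \ref{approx}. Continuity at $(x,\infty)$ is clear for $x\in X$. For $x\in Z$ it follows from the estimate $(h_w(x',t)|x)_w\geqslant\min\{t,(x'|x)_w\}-C$ for Gromov products at $w$.
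\end{proof}

The following argument adapts the method of Bestvina and Mess \cite{BM} for boundaries of groups.

\begin{lemma}\label{sphere}
The space $Z$ is an LLC $2$-sphere with $\diam Z\asymp1$. Every point of $X$ is within bounded distance of a geodesic ray from $o$.
\end{lemma}

\begin{proof}
For open subsets of $\Xb$, write $U\prec U'$ if $U\subset U'$, if $U\cap X$ is contractible in $U'\cap X$, and if $\Xb\setminus U'$ is contractible in $\Xb\setminus U$. Empty sets count as contractible here. There is $M>1$ such that, for $\xi\in Z$ and $r>0$,
\begin{equation}\label{prec}
D(\xi,r)\prec D(\xi,Mr),\qquad \Xb\setminus\overline D(\xi,Mr)\prec\Xb\setminus\overline D(\xi,r).
\end{equation}
To see this, contract $\overline D(\xi,r)$ by $h_w$ with $w\in X\cap D(\xi,r)$, and contract $\Xb\setminus D(\xi,Mr)$ by $h_o$. The tracks stay in the required sets by \eqref{sigma}, since $(p|\xi)\geqslant\min\{(w|\xi),(x|\xi)\}-C$ for $p\in[w,x]$, and $(p|\xi)\leqslant(x|\xi)+C$ for $p\in[o,x]$.

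As $\Xb$ is contractible, $H^q_c(U)=\widetilde H^{q-1}(\Xb\setminus U)$ for $q\geqslant1$, and $H^0_c(U)=0$ if $U\neq\Xb$. Poincar\'e duality in the $3$-manifold $U\cap X$ gives an exact sequence
\begin{equation}\label{exact}
H^q_c(U)\longrightarrow H^q_c(U\cap Z)\overset{\partial}{\longrightarrow}H_{2-q}(U\cap X)\longrightarrow H^{q+1}_c(U),
\end{equation}
which is natural for inclusions. For $a\in H^2_c(U\cap Z)$, let $\deg a\in\Z/2$ be the augmentation of $\partial a$. It is preserved by inclusions.

Let $U\prec U'\prec U''$ and $a\in H^q_c(U\cap Z)$. Assume $\deg a=0$ if $q=2$, and $U'\neq\Xb$ if $q=0$. Then $\partial a$ vanishes in $U'$. So the image of $a$ in $U'$ comes from $H^q_c(U')$, and hence
\begin{equation}\label{dies}
a\ \text{ maps to }0\text{ in }H^q_c(U''\cap Z).
\end{equation}
Moreover, $\deg$ is onto whenever $U\cap Z\neq\emptyset$. Indeed, \eqref{prec} gives a nonempty $U_0\prec U$. The class of a point of $U_0\cap X$ maps to zero in $H^3_c(U)$, so it is in the image of $\partial$.

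Thus every point of $Z$ has arbitrarily small neighborhoods $O\subset O'$ in $Z$ with this property: for every nonempty open $W\subset O$, the image of $H^q_c(W)\to H^q_c(O')$ is $\Z/2$ if $q=2$ and is $0$ otherwise. In other words, the finite-dimensional compact metric space $Z$ is a cohomology $2$-manifold. By Wilder's theorem it is a closed surface (see \cite[Section V.16]{Br}). Taking $U=\Xb$ in \eqref{exact} shows that $Z$ has the cohomology of $\Sp^2$. So it is a sphere.

Now Poincar\'e duality on $Z$ identifies $H^2_c(U\cap Z)$ with $H_0(U\cap Z)$, and $\deg$ with the augmentation. By \eqref{dies}, any two points of $U\cap Z$ are joined by a path in $U''\cap Z$. With \eqref{prec}, this proves that $Z$ is LLC.

Let $w,p\in X$ and $B=B(p,d(p)/2)$. The restriction $H^2(\Xb\setminus B)\to H^2(Z)$ is identified with the isomorphism $H^3_c(B)\to H^3_c(X)$. So $Z$ is not contractible in $\Xb\setminus B$. By Lemma \ref{cone}, $p$ is within $R+1$ of a ray from $w$. Taking $w=o$ gives the last assertion. Finally, take $p=o$ and $w$ far out on a ray $[o,\xi)$. We obtain a ray $[w,\zeta)$ with $(\xi|\zeta)\leqslant C$, so $\diam Z\gtrsim1$.
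\end{proof}

\section{The mapping theorem}

\begin{proof}[Proof of Theorem \ref{general}]
The first assertion is contained in Lemmas \ref{hyp} and \ref{sphere}. Assume also (G3). Let $E,F$ be as in Lemma \ref{BK}, and choose $\xi\in E$. Put $r_i=8^iC_*\diam E$, and let $J$ be the number of $i\geqslant1$ with $4r_i\leqslant\dist(E,F)$. For $i\leqslant J$, each chain from near $E$ to near $F$ contains a subchain from $D(\xi,r_i)$ to $Z\setminus D(\xi,2r_i)$ lying in $\{r_i/2<\sigma(\xi,\cdot)<3r_i\}$. Restrict the weights given by (G3) to these disjoint annuli, and take their average. This bounds the modulus by $C_*/J$. By Lemma \ref{BK}, $Z$ is quasisymmetrically equivalent to $\Sp^2$.

Two proper geodesic hyperbolic spaces are quasi-isometric if their boundaries are connected and quasisymmetrically equivalent, and in each of them the rays from a base point are coarsely dense \cite[Theorems 7.4 and 8.2]{BS}. So $X$ is quasi-isometric to $\Hy^3$. By Lemma \ref{UC} and Theorem \ref{rigid}, $\Omega$ is equivalent to $\B^3$.

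Conversely, let $\Omega$ be equivalent to $\B^3$. Then (G1) holds by Theorem \ref{GV}, and (G2) by uniform contractibility. The quasi-isometry $X\to\Hy^3$ induces a quasisymmetric map $f:Z\to\Sp^2$. With balls taken in $Z$, put
$$\omega(v)=C\,\frac{\diam f(D(v,s))}{\diam f(D(\xi,r))}\quad\text{for }v\in V\cap D(\xi,3r),$$
and $\omega(v)=0$ otherwise. By quasisymmetry, $\omega$ is admissible for the chains in (G3). The sets $f(D(v,s/2))$ are disjoint and contain disks of comparable diameter. Comparing areas gives $\sum\omega(v)^2\lesssim1$.
\end{proof}

It remains to deduce (G3) from (G1), (G2) and \eqref{reg}, which we now assume. For $\xi\in Z$ and $0<r\leqslant1$, let $z(\xi,r)$ be the point at $k$-distance $t_r=\epsilon^{-1}\log(1/r)$ from $o$ on a fixed ray $[o,\xi)$. We shall use $d(z(\xi,r))$ in the role that $\diam f(D(\xi,r))$ played above. The next two lemmas supply the necessary estimates of length and area.

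\begin{lemma}\label{cross}
For every $M\geqslant1$ there is $C=C(M)$ with the following property. Let $w=z(\xi,r)$, and let $x,y\in X\cap D(\xi,Mr)$ satisfy $\sigma(x,y)\geqslant r/M$. Then every curve in $\Omega$ from $x$ to $y$ has Euclidean length at least $d(w)/C$ inside $B(w,Cd(w))$.
\end{lemma}

\begin{proof}
By \eqref{sigma}, the products $(x|\xi)$ and $(y|\xi)$ are at least $t_r-C$, while $(x|y)\leqslant t_r+C$ and $k(x,y)\gtrsim1$. Hence $|(x|y)-t_r|\leqslant C$. By thinness of triangles, some $p\in[x,y]$ has $k(p,w)\leqslant C$. In particular $d(p)\asymp d(w)$, $|p-w|\lesssim d(w)$ and $\length[x,y]\gtrsim d(w)$.

By Lemma \ref{GH}, the curve meets $B(p,C_0d(p))$. If it leaves $B(p,2C_0d(p))$, it has length at least $C_0d(p)$ in that ball. If not, we use the length inequality of Lemma \ref{GH}.
\end{proof}

The second estimate is a relative of V\"ais\"al\"a's wall theorem \cite{V4}, localized in the metric $\sigma$. Its proof follows that of Besicovitch's length--area inequality.

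\begin{lemma}\label{wall}
There is $C$ such that, for $w=z(\xi,r)$ and $0<\delta<d(w)/C$,
$$\vol\{z\in X\cap D(\xi,r/2)\cap B(w,Cd(w)):\ d(z)<2\delta\}\geqslant\delta\,d(w)^2/C.$$
\end{lemma}

\begin{proof}
Let $\eta>0$ be a small constant, fixed at the end. We first find a continuous map $q:[0,1]^2\to Z\cap D(\xi,\eta r)$ such that the images of opposite sides are at distance $\gtrsim\eta r$.

Let $Z$ be $\lambda$-LLC. Let $t$ be a small multiple of $\eta r$, and $u=t/(20\lambda)$. Join $\xi$ to $Z\setminus D(\xi,t)$ by consecutive paths $\alpha_1,\dots,\alpha_N$ in $Z$, each of diameter at most $u$, with $N$ minimal. They lie in $D(\xi,2t)$. If $|i-j|\geqslant3$, then $\dist(\alpha_i,\alpha_j)\geqslant u/(4\lambda)$, since otherwise three paths could replace four or more. Choose $i$ and $m\in\alpha_i$ with $\sigma(m,\xi)=t/2$. Three sides of the square will be
$$\alpha_1\cdots\alpha_{i-1},\qquad \alpha_i\alpha_{i+1},\qquad \alpha_{i+2}\cdots\alpha_N.$$
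By LLC, neither of the disjoint closed sets $Z\cap\overline D(m,t/(4\lambda))$ and $Z\setminus D(\xi,2\lambda t)$ separates $\xi$ from the endpoint of $\alpha_N$. By Janiszewski's theorem their union does not separate these points either. A path avoiding the union is the fourth side. Opposite sides are at distance $\gtrsim t$.

The loop so obtained lies in $D(\xi,2\lambda t)$. By LLC, the nonempty set $Z\setminus D(\xi,4\lambda^2t)$ is contained in a continuum that misses the loop. The complementary components of a continuum in the sphere are simply connected. So the loop extends to the required map $q$.

Define $\Gamma(y,\tau)=h_o(q(y),\tau)$ for $y\in[0,1]^2$ and $\tau_0\leqslant\tau<\infty$. We have $\sigma(\Gamma(y,\tau),q(y))\lesssim e^{-\epsilon\tau}$. So with $\tau_0=t_r+C(\eta)$ the following hold.
\begin{itemize}
\item The image of $\Gamma$ lies in $X\cap D(\xi,2\eta r)$.
\item For $j=1,2$, the images $L_j$ and $L_j'$ of the faces $\{y_j=0\}$ and $\{y_j=1\}$ are at $\sigma$-distance $\gtrsim\eta r$.
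\item The image of the face $\{\tau=\tau_0\}$ is within bounded $k$-distance of $w$.
\end{itemize}

Let $B=\overline B(w,C_1d(w))$ with $C_1$ large. For $z\in\Omega$, let $f_j(z)$ be the infimum of the Euclidean length inside $B$ of curves in $\Omega$ from $L_j$ to $z$. Then $f_j$ is locally $1$-Lipschitz and vanishes on $L_j$. By Lemma \ref{cross}, $f_j\geqslant c_1d(w)$ on $L_j'$. The map $f=(f_1,f_2)$ is constant on each component of $\Omega\setminus B$, so it takes only countably many values outside $B$.

Put $f_3=\chi d$, where $\chi:\R^3\to[0,1]$ is continuous, has compact support and equals $1$ on $B$. On the image of $\{\tau=\tau_0\}$ we have $f_3=d\asymp d(w)$, and so $f_3>\delta$. The set $\{f_3\geqslant\delta\}$ is compact in $\Omega$, so $f_3<\delta$ on the image of $\{\tau=\tau_1\}$ for some $\tau_1$. Apply the Poincar\'e--Miranda theorem to $(f_1,f_2,f_3)\circ\Gamma$ on $[0,1]^2\times[\tau_0,\tau_1]$. It shows that the image under $f$ of
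$$E=\{z\in B\cap\operatorname{im}\Gamma:\ d(z)=\delta\}$$
contains all but countably many points of $[0,c_1d(w)]^2$.

Take a maximal $\delta/2$-separated subset $\{z_i\}$ of $E$. Each $f_j$ oscillates by at most $\delta$ on $B(z_i,\delta/2)\subset\Omega$. So there are at least $(c_1d(w)/\delta)^2$ points $z_i$. The balls $B(z_i,\delta/4)$ are disjoint and have $k$-diameter less than $1$. By \eqref{sigma} they lie in $D(\xi,C_2\eta r)$, with $C_2$ independent of $\eta$. Fixing $\eta\leqslant1/(2C_2)$ and adding their volumes proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{general} we only need to verify (G3). Let $V$ be a maximal $s$-separated subset of $Z$, and let $r/s$ be large. Put $w=z(\xi,r)$ and $w_v=z(v,s)$ for $v\in V$. For a large constant $C_3$, define
$$\omega(v)=C_3\,\frac{d(w_v)}{d(w)}\quad\text{if }w_v\in B(w,C_3d(w)),$$
and $\omega(v)=0$ otherwise.

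A chain from $D(\xi,r)$ to $Z\setminus D(\xi,2r)$ has a subchain in $D(\xi,3r)$ whose ends are at distance at least $r$. For consecutive points $v,v'$ of it we have $k(w_v,w_{v'})\leqslant C$. So $[w_v,w_{v'}]$ has Euclidean length $\lesssim d(w_v)$, and $d\asymp d(w_v)$ along it. Since $\sigma(v,w_v)\lesssim s$, Lemma \ref{cross} applies with $M=4$ to the union of these geodesics. If $[w_v,w_{v'}]$ meets the ball $B(w,Cd(w))$ of that lemma, then $d(w_v)\lesssim d(w)$ and $|w_v-w|\lesssim d(w)$. Therefore $\omega$ is admissible once $C_3$ is large.

If $\omega(v)\neq0$, then $d(w_v)\leqslant(C_3+1)d(w)$. Choose $\delta$ so small that Lemma \ref{wall} applies to each of the finitely many points $w_v$ with $\omega(v)\neq0$. The balls $D(v,s/2)$ are disjoint. Hence, by \eqref{reg},
$$\delta\sum_{\omega(v)\neq0}d(w_v)^2\lesssim\vol\{z\in\Omega\cap B(w,C_4d(w)):\ d(z)<2\delta\}\lesssim\delta\,d(w)^2.$$
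Thus $\sum\omega(v)^2\lesssim1$, which is (G3).
\end{proof}

\section{Applications: extensions and Carleson measures}

Every quasisymmetric or bi-Lipschitz embedding of a line in the plane extends to a map of the plane of the same kind (see \cite{Tu}). This fails in space \cite{G2}. Theorem \ref{rigid} identifies the obstruction.

\begin{theorem}\label{ext}
Let $n\geqslant3$, $n\neq4$. A quasisymmetric (respectively bi-Lipschitz) embedding $f:\R^{n-1}\to\R^n$ extends to a quasiconformal (respectively bi-Lipschitz) homeomorphism of $\R^n$ if and only if both components of $\R^n\setminus f(\R^{n-1})$ are uniformly contractible. For $n=3$ it is equivalent that both satisfy {\rm(G2)}.
\end{theorem}

\begin{proof}
Necessity was noted in Section 2. For $n=3$, the proof of Lemma \ref{UC} used only (G2) and the connectedness of the complement, which gives the last statement.

Let $\Omega$ be either component. Its boundary is $f(\R^{n-1})$, and it is a uniform domain \cite{V2}. In particular \cite{GO},
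$$k(z,z')\leqslant C\log\Big(1+\frac{|z-z'|}{\min\{d(z),d(z')\}}\Big)+C.$$
Put $r(x,t)=\diam f(B(x,t))$ for $t>0$. Choose $\phi(x,t)\in\Omega$ with
\begin{equation}\label{cork}
|\phi(x,t)-f(x)|\asymp d(\phi(x,t))\asymp r(x,t).
\end{equation}
By quasisymmetry, two points of the upper half-space are at bounded hyperbolic distance if and only if their images are at bounded $k$-distance. The image of $\phi$ is coarsely dense. Both spaces are geodesic, so $\phi$ is a quasi-isometry. By Theorem \ref{rigid} we may take $\phi$ to be a bi-Lipschitz homeomorphism $\Hy^n\to X$, and \eqref{cork} still holds.

Doing this on both sides gives a bijection $F$ of $\R^n$ extending $f$. By \eqref{cork} and quasisymmetry,
$$|F(p)-f(x)|\asymp r(x,|p-x|),\qquad x\in\R^{n-1},\ p\in\R^n.$$
So $F$ is a homeomorphism whose linear dilatation is uniformly bounded at all points, and it is quasiconformal. If $f$ is bi-Lipschitz, then $r(x,t)\asymp t$. The pointwise Lipschitz constants of $F$ and $F^{-1}$ are then uniformly bounded, so $F$ is bi-Lipschitz.
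\end{proof}

We close with the three-dimensional counterpart of Theorems 3.3 and 3.4 of \cite{WZ}. For a homeomorphism $\varphi:\B^3\to\Omega$, define the pull-back of a measure $\mu$ on $\Omega$ by
$$\varphi^*d\mu=\Big(\frac{1-|x|}{d(\varphi(x))}\Big)^2d(\mu\circ\varphi).$$
The push-forward is the inverse operation.

\begin{theorem}
Let $\Omega\subset\R^3$ be a chord-arc domain satisfying {\rm(G1)} and {\rm(G2)}. Then there is a quasisymmetric homeomorphism $\varphi:\overline{\B^3}\to\overline\Omega$ such that
\begin{description}
\item[(S1)] $\varphi$ is bi-Lipschitz for the quasihyperbolic metrics,
\item[(S2)] $\nu(E)=\operatorname{area}(\varphi(E))$ is an $A_\infty$ measure on $\Sp^2$.
\end{description}
The pull-back $\varphi^*$ maps $CM(\Omega)$ onto $CM(\B^3)$, with equivalence of norms, and $CM_0(\Omega)$ onto $CM_0(\B^3)$.
\end{theorem}

\begin{proof}
Theorems \ref{main} and \ref{rigid} give a map with (S1). A quasiconformal map between bounded uniform domains extends to a quasisymmetric map of the closures \cite{V1}, quantitatively once $\varphi(0)$ is chosen to maximize $d$. A quasisymmetric map of $\Sp^2$ onto an Ahlfors $2$-regular space satisfies (S2) by \cite[Theorem 7.11]{HK}.

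The rest is as in the plane. Take a system of dyadic cubes $Q$ on $\Sp^2$, with corresponding Whitney regions $W_Q$ partitioning $\B^3$. For $x\in W_Q$ we have $\nu(Q)\asymp d(\varphi(x))^2$. Hence
$$c_Q:=\frac{\mu(\varphi(W_Q))}{\nu(Q)}\asymp\frac{\varphi^*\mu(W_Q)}{\operatorname{area}(Q)}.$$
By quasisymmetry, the Carleson norms of $\mu$ and $\varphi^*\mu$ are comparable to
$$N(m)=\sup_{Q_0}\frac1{m(Q_0)}\int_{Q_0}\sum_{Q\subset Q_0}c_Q\mathbf 1_Q\,dm$$
for $m=\nu$ and for $m$ equal to area, respectively. By the John--Nirenberg lemma for Carleson sequences, the integrand exceeds $tN(m)$ on a set of $m$-measure at most $Ce^{-t/C}m(Q_0)$. By (S2), such an estimate passes from either measure to the other. So the two norms are comparable. Restricting the supremum to cubes below a given size gives the statement for vanishing Carleson measures.
\end{proof}

\end{document}
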